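\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\tv}{\tilde v}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Slow decay for NLS with weighted data]{Weighted initial data need not give the linear decay rate for defocusing $L^2$-subcritical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of the defocusing equation $i\partial_tu+\frac12\Delta u=|u|^pu$ on $\R^d$ with $p<4/d$ are global. For data of finite energy and variance they are known to decay like free waves in $L^q$ for $q\le p+2$. The linear rate $t^{-d/2}$ in $L^\infty$ is known for special classes of data. We prove: If $d\ge3$ and $4/d^2<p<4/(d+2\sqrt{d-1})$, then there are data with any prescribed finite number of derivatives and weights for which $\|u(t)\|_{L^\infty}\approx t^{-d/2+\gamma}$ with $\gamma>0$. This interval contains long range powers, short range powers and the borderline power $2/d$.
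\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the defocusing initial value problem
\begin{equation}\label{NLS}
\begin{cases} i\partial_tu+\frac12\Delta u=|u|^pu,\\ u(0,x)=u_0(x),\end{cases}
\end{equation}
where $u:\R\times\R^d\to\mathbb C$ and $0<p<4/d$. The power is \emph{short range} if $p>2/d$ and \emph{long range} otherwise. Solutions exist for all time, so the question is how they disperse.

A free wave with integrable data satisfies
\begin{equation}\label{linear}
\|u(t)\|_{L^\infty}\lesssim t^{-d/2}.
\end{equation}
It is a long-standing problem to decide whether \eqref{linear} holds for every solution of \eqref{NLS} whose data are sufficiently smooth and localized. For data of finite energy and variance, the pseudoconformal law of Ginibre and Velo \cite{GV} gives the linear rate in $L^q$ for $2\le q\le p+2$; see \cite[Chapter 7]{C}. The bound \eqref{linear} itself is known for small data when $p=2/d$ and $d\le3$ \cite{HN}, and for large data in the integrable case $d=1$, $p=2$ \cite{DZ}. For $p\ge2/d$ it is also known for nonvanishing data that carry a sufficiently strong quadratic phase \cite{CN1,CN2}. The slowly decaying solutions of \cite{CW2} come from data that decay slowly in space.

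The scattering theory has a similar gap. In the short range case, data of finite energy and variance scatter in $L^2$ \cite{TY} and in $H^1$ \cite{BGTV}, and certain weights of order less than one suffice for $L^2$ scattering \cite{SW}. Scattering in the weighted norm is known from the Strauss exponent upward \cite{T,CW1}; see \cite{BFGV} for recent work on this topic. For $p>\max(\frac2d,\frac4{d+2})$, an a priori bound in the scale invariant weighted norm implies scattering \cite{KMMV}.

The pseudoconformal transform sends $u$ to the function $v$ defined by
\begin{equation}\label{PC}
u(t,x)=t^{-d/2}e^{i|x|^2/2t}\,\overline{v(\tau,y)},\qquad \tau=1/t,\quad y=x/t .
\end{equation}
It exchanges weights on $u$ for derivatives of $v$. Blue and Colliander \cite{BC} used this at $p=4/d$ to show that if $v$ cannot lose $H^s$ regularity, then data in $H^{0,s}=\{\langle x\rangle^su_0\in L^2\}$ scatter in $H^{0,s}$. We use the same exchange in the opposite direction. The bound \eqref{linear} says that $v$ stays bounded as $\tau\to0$, and we construct a regular $v$ which blows up at $\tau=0$.

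Data will be measured in the spaces
\[
\Sigma^K=\{f:\ x^\delta\partial^\alpha f\in L^2\text{ for }|\alpha|+|\delta|\le K\}.
\]

\begin{proposition}\label{main}
Let $d\ge3$ and
\begin{equation}\label{range}
\frac4{d^2}<p<\frac4{d+2\sqrt{d-1}},\qquad b_*=\frac{d-1}{d-1+(2p^{-1/2}-1)^2}.
\end{equation}
For every integer $K\ge1$ there are $u_0\in\Sigma^K$ and a number $b$, which can be taken arbitrarily close to $b_*$, such that $b_*<b<\frac12$, $\gamma=\frac d2-\frac{2b}p>0$, and the solution of \eqref{NLS} satisfies, for $t\ge1$,
\begin{equation}\label{pointwise}
|u(t,x)|\approx t^{-d/2}\Big(t^{-b}+\frac{|x|}t\Big)^{-\gamma/b}\quad(|x|\le t),
\qquad |u(t,x)|\lesssim t^{-d/2}\quad(|x|\ge t).
\end{equation}
In particular $\|u(t)\|_{L^\infty}\approx t^{-d/2+\gamma}=t^{-2b/p}$, and \eqref{linear} fails.
\end{proposition}

The interval \eqref{range} contains $2/d$ in its interior for every $d\ge3$. For $d=3$ and $p=\frac23$, the exponent $2b_*/p$ is $1.463\ldots$ instead of $\frac32$. Since $b<\frac12$, we have $t\|u(t)\|_{L^\infty}^p\to\infty$, so the solution never becomes perturbative, even in the short range case. In that case its scattering state has an unbounded Fourier transform and lies outside the scale invariant weighted space (Corollary \ref{scat}). By scaling, $u_0$ can be made arbitrarily small in $H^K$.

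Thus no finite amount of smoothness and decay implies \eqref{linear}. We do not obtain a single Schwartz datum, and we make no claim about stability, about $d\le2$, or about powers outside \eqref{range}.

The closest earlier work is that of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2}, who obtained blow up for the defocusing energy supercritical equation from imploding solutions of the Euler equations; see also \cite{OA}. We take from them the use of an Euler profile and the limit in which two sonic points merge. Our profile is a different one: in the original variables it expands for all time. We also need only finite regularity at the sonic point, as at the light cone in \cite{KST}. The remaining ingredients are WKB expansions in hydrodynamic variables \cite{G}, a linearized form of the modulated energy \cite{LZ}, nonvanishing solutions as a way around the low regularity of $|u|^pu$ \cite{CN1}, and integration away from the singular time \cite{M,BW}.

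The rest of the introduction recalls the Cauchy theory and the transformed equation. Section \ref{s2} proves Proposition \ref{main}. Section \ref{s3} describes the scattering state.

We write
\[
\ell=\frac4p,\qquad \sigma=\frac{dp}4=\frac d\ell\in(0,1),\qquad \beta=1-b,\qquad \mu=2-4b,
\]
so that $p\gamma=2(\sigma-b)$. Implicit constants may depend on all parameters, including $b$. The constants $C_*$, $C_1$, $C_2$ depend only on $d$ and $p$.

\subsection{Well-posedness theory}

\begin{theorem}[\cite{C}, \cite{TY}]\label{wp}
Let $0<p<4/d$. For $u_0\in H^1$, problem \eqref{NLS} has a global solution in $C(\R;H^1)$, which is unique in this class. If $p>2/d$ and $u_0\in\Sigma^1$, there is $u_+\in L^2$ with $\|u(t)-e^{it\Delta/2}u_+\|_{L^2}\to0$ as $t\to\infty$.
\end{theorem}

\subsection{The pseudoconformal transform and hydrodynamic variables}

At each fixed time, \eqref{PC} is a bijection of $\Sigma^K$. A direct computation shows that $u$ solves the equation in \eqref{NLS} if and only if
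\begin{equation}\label{veq}
i\partial_\tau v+\tfrac12\Delta v=\tau^{2\sigma-2}|v|^pv .
\end{equation}
For a pair of real functions $\Psi=(a,\phi)$, put $\cE(\Psi)=\tau\partial_\tau\Psi+\cN(\Psi)$, where
\begin{equation}\label{N}
\begin{aligned}
\cN_1&=\tau\big(\nabla\phi\cdot\nabla a+\tfrac12\Delta\phi\big),\\
\cN_2&=\tfrac\tau2|\nabla\phi|^2+\tau^{2\sigma-1}e^{pa}-\tfrac\tau2\big(\Delta a+|\nabla a|^2\big).
\end{aligned}
\end{equation}
Then $\tv=e^{a+i\phi}$ satisfies
\begin{equation}\label{approxeq}
i\partial_\tau\tv+\tfrac12\Delta\tv=(V+R)\tv,\qquad V=\tau^{2\sigma-2}e^{pa},\qquad R=\frac{i\cE_1-\cE_2}\tau .
\end{equation}
The last term of $\cN_2$ is the \emph{quantum pressure}. Without it, $\cE=0$ is a compressible Euler system.

\section{Slow decay for initial data in $\Sigma^K$}\label{s2}

We construct a solution of \eqref{veq} of size $\tau^{-\gamma}$ on a ball of radius $\tau^b$. Because $b<\frac12$, the quantum pressure is smaller than the other terms by a factor $\tau^\mu$, and the leading term is a self-similar Euler flow.

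This flow crosses a sonic sphere, where it has only finitely many derivatives. The point of the argument is that the number of derivatives tends to infinity as $b\downarrow b_*$, while the Lipschitz norm of the velocity stays bounded. The number of derivatives limits the accuracy of an approximate solution. The Lipschitz norm limits the polynomial rate at which errors grow. For $b$ close to $b_*$, the accuracy therefore exceeds the growth.

Subsection \ref{ss1} constructs the Euler flow. Subsection \ref{ss2} corrects it for the quantum pressure, and Subsection \ref{ss3} localizes it. Subsection \ref{ss4} bounds the linearized flow. Subsection \ref{ss5} produces an exact solution and transforms it back.

\subsection{$\xi\mapsto(U,Z)$: the Euler profile}\label{ss1}

Let $r=|y|\tau^{-b}$ and $\xi=\log r$, and let a dot denote $\partial_\xi=r\partial_r$. Given functions $U(\xi)$ and $Z(\xi)>0$, put
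\[
W=1-U,\qquad q=U-\beta=b-W,\qquad D=q^2-Z .
\]
The profile equations are
\begin{equation}\label{profile}
q\dot U+\tfrac\ell2\dot Z+\ell Z=U(1-U),\qquad \dot U+\tfrac\ell2q\,\dot Z/Z=\ell-(\ell+d)U .
\end{equation}
Define
\[
e^{pa_0}=\tfrac\ell2r^2Z,\qquad \phi_0=\frac{r^2}{1-2b}\big(\tfrac12W^2-bW+\tfrac\ell2Z\big).
\]
The first equation in \eqref{profile} gives $\dot\phi_0=r^2W$. The definition of $\phi_0$ and the second equation then read
\[
(2b-1)\phi_0-b\dot\phi_0+\tfrac12r^{-2}\dot\phi_0^2+e^{pa_0}=0,\qquad
-\gamma-q\dot a_0+\tfrac12(dW+\dot W)=0 .
\]
These say that
\begin{equation}\label{Psi0}
\Psi_0=\big(-\gamma\log\tau+a_0(r),\ \tau^{2b-1}\phi_0(r)\big)
\end{equation}
solves $\cE=0$ with the quantum pressure removed.

\begin{lemma}\label{Lprofile}
Assume \eqref{range}. There is $C_*$ with the following property. For every $k\ge2$ there is $b\in(b_*,\min(\frac12,\sigma))$, arbitrarily close to $b_*$, and a solution $(U,Z)\in C^k(\R)$ of \eqref{profile} with $Z>0$ such that:
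\begin{enumerate}
\item $|U|+|\dot U|\le C_*$;
\item near $r=0$, the functions $U$ and $r^2Z$ are analytic in $r^2$, and $r^2Z$ does not vanish;
\item $D$ vanishes only at $\xi=0$, and at that point
\[
q>0,\qquad \dot D=\lambda_1>0,\qquad q(2b-1)+dq^2+U(1-U)=\lambda_1+\lambda_2,
\]
with $\lambda_2>(k+1)\lambda_1$;
\item for $r\ge2$ and $i\ge0$, $Z\approx r^{-2\sigma/b}$, $|\partial_\xi^iW|\lesssim r^{-\sigma/b}$ and $|\partial_\xi^{i+1}\log Z|\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The phase plane.} Put
\[
U_e=\frac{\ell b}d,\qquad Q(U)=U(1-U)-dq(U_e-U),\qquad Z_2(U)=q^2+\frac{Q(U)}\ell .
\]
Where $D\ne0$, solving \eqref{profile} for the derivatives gives
\begin{equation}\label{plane}
D\dot U=F:=U(1-U)q-d(U_e-U)Z,\qquad D\dot Z=2Z\big(Z-Z_2(U)\big).
\end{equation}
For $\beta<U<U_e$ we have $F=d(U_e-U)(Z_1(U)-Z)$, where
\begin{equation}\label{Z1}
Z_1=\frac{U(1-U)q}{d(U_e-U)},\qquad Z_1-Z_2=\frac{(\ell+d)U-\ell}{d(U_e-U)}\,(Z_2-q^2).
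\end{equation}
Expanding $Q$ gives
\[
Q=(d-1)U^2-\big((d-1)\beta+(\ell-1)b\big)U+\ell\beta b .
\]
Its discriminant has the sign of $\big(\sqrt{\ell b}-\sqrt{(d-1)\beta}\big)^2-b$. So $Q$ has a double root $U_*$ at $b=b_*$, and two roots $U_-<U_+$ for slightly larger $b$.

Let $h=\sqrt\ell-1$ and $\Gamma=d-1+h^2$. Condition \eqref{range} says that $\sqrt{d-1}<h<d-1$. At $b=b_*=(d-1)/\Gamma<\frac12$ we have $U_*=h(h+1)/\Gamma$, and the four numbers
\begin{gather*}
U_*-\beta=\frac h\Gamma,\qquad U_e-U_*=\frac{(h+1)(d-1-h)}{d\Gamma},\\
1-U_e=\frac{(d-1-h)^2}{d\Gamma},\qquad (\ell+d)U_*-\ell=\frac{(h+1)(\ell-d)}\Gamma
\end{gather*}
are positive. Also $Z_2'(U_*)=2h/\Gamma>0$, and $Z_2$ is convex. Hence, for $b$ slightly larger than $b_*$,
\[
\max\Big(\beta,\frac\ell{\ell+d}\Big)<U_-<U_+<U_e<1,
\]
and $Z_2'>0$ on $[U_-,\infty)$. The inequality $U_e<1$ is the same as $b<\sigma$, and it implies $Z_1'>0$ on $(\beta,U_e)$. By \eqref{Z1},
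\[
q^2<Z_2<Z_1\ \text{ on }(U_+,U_e),\qquad Z_1<Z_2<q^2\ \text{ on }(U_-,U_+).
\]
Let $\Omega_+$ and $\Omega_-$ be the open regions between the graphs of $Z_1$ and $Z_2$ over these two intervals. They meet at the sonic point $O=(U_+,(U_+-\beta)^2)$. In both regions $\dot U<0$ and $\dot Z<0$, and by \eqref{Z1}
\begin{equation}\label{Udot}
|\dot U|\le d(U_e-U)\frac{|Z_1-Z_2|}{|Z_2-q^2|}=(\ell+d)U-\ell\le d .
\end{equation}
On the graph of $Z_1$ the flow points down, and on the graph of $Z_2$ it points left. Both graphs are increasing. Thus $\Omega_+$ is forward invariant and $\Omega_-$ is backward invariant. By monotonicity, forward orbits in $\Omega_+$ and backward orbits in $\Omega_-$ tend to $O$.

\emph{The inner arc.} In the variables $(U,\omega)$ with $\omega=1/Z$, the system \eqref{plane} is analytic near the equilibrium $(U_e,0)$. Its linearization there is
\[
\dot U=-d(U-U_e)-c\omega,\qquad \dot\omega=2\omega,\qquad c=U_e(1-U_e)(U_e-\beta)>0 .
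\]
The unstable manifold is analytic and is parametrized analytically by $e^{2\xi}=r^2$. Its branch with $\omega>0$ satisfies (2). On this branch $U_e-U\sim c\omega/(d+2)$, so $Z_1(U)/Z\to(d+2)/d$ as $r\to0$. The branch therefore starts in $\Omega_+$ and tends to $O$.

\emph{The outer arc.} Fix $U_1\in(U_-,U_+)$ and take the orbit through $O_1=(U_1,Z_1(U_1))$. Backward, it enters $\Omega_-$ and tends to $O$. Forward, it stays in the box
\[
U_1\le U\le d+1,\qquad 0<Z\le Z_1(U_1).
\]
Indeed, in this box $D\ge D(O_1)>0$ and $Z-Z_2(U)\le Z_1(U_1)-Z_2(U_1)<0$, while $F\ge0$ on the left edge and $F<0$ on the right edge. Put $\delta=(U-U_1)+(Z_1(U_1)-Z)$. Since $F(O_1)=0$, in the box we have $|F|\le C\delta$ and $D\ge C^{-1}\delta$, with $C$ independent of $b$. Together with \eqref{Udot}, this proves (1).

On the forward orbit $Z$ decays exponentially in $\xi$, and
\[
\dot W=-\frac UqW+O(Z),\qquad \frac{\dot Z}Z=-\frac{2Z_2(U)}{q^2}+O(Z).
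\]
So $W\to0$ exponentially. Since $Z_2(1)=b\sigma$ and $q\to b$, we get $Z\approx r^{-2\sigma/b}$. Since $\sigma<1$, we then get $|W|\lesssim r^{-\sigma/b}$. Differentiating the equations gives the rest of (4).

\emph{The sonic point.} The vector field $(F,2Z(Z-Z_2))$ vanishes at $O$. Its Jacobian there is
\[
\begin{pmatrix}c_1Z_1'&-c_1\\-c_2Z_2'&c_2\end{pmatrix},\qquad c_1=d(U_e-U_+),\quad c_2=2Z .
\]
The trace is $\partial_UF+2Z=q(2b-1)+dq^2+U(1-U)$, which is positive. The determinant $c_1c_2(Z_1'-Z_2')$ is $Q'(U_+)$ times a bounded positive factor. The characteristic polynomial is negative at $c_2$. Hence the eigenvalues satisfy $0<\lambda_1<c_2<\lambda_2$, and $\kappa=\lambda_2/\lambda_1\to\infty$ as $b\downarrow b_*$. The eigenvector of $\lambda_i$ has slope $c_2Z_2'/(c_2-\lambda_i)$. This slope is negative for $\lambda_2$. For $\lambda_1$ it exceeds $Z_2'>2q$, so that eigenvector is transverse to $\{D=0\}$.

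Choose $b$ so that $\kappa>k+1$ and $\kappa$ is not an integer. By Poincar\'e's linearization theorem for nonresonant nodes \cite[\S5]{IY}, there are analytic coordinates $(X,Y)$ at $O$ in which the field is $\lambda_1X\partial_X+\lambda_2Y\partial_Y$. The inner arc lies above and to the right of $O$, and the outer arc approaches from below and to the left. So neither is tangent to the eigenvector of $\lambda_2$, and they have the form $Y=c_\pm|X|^\kappa$ on the two sides $\pm X>0$.

Their union with $O$ is a $C^{k+1}$ curve, along which $D$ has a simple zero. Therefore $d\xi/dX=D/(\lambda_1X)$ is $C^k$ and nonzero near $X=0$. Translate $\xi$ on each arc so that $O$ is reached at $\xi=0$. This gives a $C^k$ solution with $\dot D(0)=\lambda_1$, which proves (3).
\end{proof}

\subsection{$(g_1,g_2)\mapsto(a,\phi)$: the correctors}\label{ss2}

Linearizing the Euler system at $\Psi_0$ in the direction $(\tau^\nu a(r),\tau^{2b-1+\nu}\phi(r))$ leads to
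\begin{equation}\label{lin}
\begin{aligned}
\nu a-q\dot a+r^{-2}\big(\dot a_0\dot\phi+\tfrac12\ddot\phi+\tfrac{d-2}2\dot\phi\big)&=g_1,\\
(\nu+2b-1)\phi-q\dot\phi+2r^2Za&=g_2 .
\end{aligned}
\end{equation}
Let $\vartheta_0=r^{-\sigma/b}$. We say that a pair of radial functions $(f_1,f_2)$ belongs to $\mathcal P^j(g)$ if it is $C^j$, is analytic in $r^2$ near $r=0$, and satisfies
\[
|\partial_\xi^if_1|\lesssim g,\qquad|\partial_\xi^if_2|\lesssim g\,r^2\vartheta_0\qquad(r\ge2,\ i\le j).
\]

\begin{lemma}\label{Lcorr}
Let $\nu>0$ and $3\le j\le k$. If $(g_1,g_2)\in\mathcal P^j(r^{\nu/b}\vartheta_0)$, then \eqref{lin} has a solution $(a,\phi)\in\mathcal P^{j-1}(r^{\nu/b})$.
\end{lemma}

\begin{proof}
The second equation determines $a$ from $\phi$. With $\Lambda=2+\dot Z/Z=p\dot a_0$, the first becomes
\begin{equation}\label{scalar}
-D\ddot\phi+B\dot\phi-(\nu+q\Lambda)(\nu+2b-1)\phi=2r^2Zg_1-(\nu+q\Lambda)g_2+q\dot g_2,
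\end{equation}
where
\[
B=q(2\nu+2b-1)+q^2\Lambda-q\dot U+Z\big(d-2+\tfrac\ell2\Lambda\big).
\]

\emph{The origin.} After division by $Z$, equation \eqref{scalar} reads
\[
(1+O(r^2))\ddot\phi+(d-2+O(r^2))\dot\phi+O(r^2)\phi=O(r^2),
\]
with all coefficients analytic in $r^2$. Since $2i(2i+d-2)\ne0$ for $i\ge1$, the method of Frobenius gives a solution analytic in $r^2$. It extends to all $\xi<0$.

\emph{The sonic point.} At $\xi=0$ we have $Z=q^2$. The first equation of \eqref{profile} and Lemma \ref{Lprofile}(3) give
\[
B(0)=2\nu q+q(2b-1)+dq^2+U(1-U)-\dot D=2\nu q+\lambda_2 .
\]
So near $\xi=0$ the function $\psi=\dot\phi$ solves
\[
\xi\dot\psi=c\psi+\tilde c\phi+g,\qquad c,\tilde c\in C^{k-1},\quad g\in C^{j-1},\quad c_0:=c(0)>k .
\]
Multiplying $\psi$ by the $C^{k-1}$ factor $\exp(-\int_0^\xi(c-c_0)\,d\xi'/\xi')$ reduces this to $\xi\dot\psi=c_0\psi+f$, where $f$ is a combination of $\phi$ and $g$. For small $\varepsilon$ and $0<\pm\xi<\varepsilon$,
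\begin{equation}\label{rep}
\psi(\xi)=\Big|\frac\xi\varepsilon\Big|^{c_0}\psi(\pm\varepsilon)-\int_\xi^{\pm\varepsilon}\Big|\frac\xi{\xi'}\Big|^{c_0}f(\xi')\frac{d\xi'}{\xi'} .
\end{equation}
Combine this with $|\phi(\xi)-\phi(\pm\varepsilon)|\le C\varepsilon\sup|\psi|$. It follows that $\psi$ is bounded and that the limits $\phi(0\pm)$ exist. For the homogeneous solution with $\phi(\varepsilon)=1$ and $\psi(\varepsilon)=0$, it also follows that $\phi(0+)=1+O(\varepsilon)\ne0$. We can therefore choose a solution on $\xi>0$ with $\phi(0+)=\phi(0-)$.

We claim that if $f\in C^i$ with $i<c_0$, then $\psi$ extends across $0$ as a $C^i$ function. Subtract from $\psi$ the polynomial solution that corresponds to the Taylor polynomial of $f$ of degree $i$. Then $f^{(l)}=o(|\xi|^{i-l})$ for $l\le i$, and \eqref{rep} gives $\psi=o(|\xi|^i)$. The identity $\xi\psi^{(l+1)}=(c_0-l)\psi^{(l)}+f^{(l)}$ gives $\psi^{(l)}=o(|\xi|^{i-l})$ for $l\le i$, which proves the claim. Starting from the continuity of $\phi$ and applying the claim repeatedly, we obtain $\phi\in C^j$ and $a\in C^{j-1}$.

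\emph{Infinity.} Write $a=r^{\nu/b}\hat a$ and $\phi=r^{\nu/b+2}\vartheta_0\hat\phi$. By Lemma \ref{Lprofile}(4), the system \eqref{lin} takes the form
\[
q\,\partial_\xi\hat\phi=-(1-\sigma)\hat\phi+O(\vartheta_0)\cdot(1,\hat a,\hat\phi),\qquad
q\,\partial_\xi\hat a=O(\vartheta_0)\cdot(1,\hat a,\hat\phi,\partial_\xi\hat\phi,\partial_\xi^2\hat\phi).
\]
Here each $O(\vartheta_0)$ is a vector of coefficients whose first $j$ derivatives obey the same bound. Use the first equation and its derivative to eliminate $\partial_\xi\hat\phi$ and $\partial_\xi^2\hat\phi$ from the second. For large $r$ this gives $\partial_\xi\hat a=O(\vartheta_0)\cdot(1,\hat a,\hat\phi)$. Since $\vartheta_0$ is integrable in $\xi$ and $(1-\sigma)/q>0$, Gronwall's inequality bounds $\hat a$ and $\hat\phi$. The equations then bound their derivatives.
\end{proof}

For $j\ge1$, put $\Psi_j=(\tau^{j\mu}a_j(r),\tau^{2b-1+j\mu}\phi_j(r))$. The terms of relative order $\tau^{j\mu}$ in $\cE(\sum\Psi_i)$ cancel exactly when $(a_j,\phi_j)$ solves \eqref{lin} with $\nu=j\mu$ and
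\begin{align*}
g_1&=-\sum_{i=1}^{j-1}\nabla\phi_i\cdot\nabla a_{j-i},\\
g_2&=-\frac12\sum_{i=1}^{j-1}\nabla\phi_i\cdot\nabla\phi_{j-i}-e^{pa_0}\Pi_j+\frac12\Delta a_{j-1}+\frac12\sum_{i=0}^{j-1}\nabla a_i\cdot\nabla a_{j-1-i}.
\end{align*}
Here $\nabla$ acts on $y\tau^{-b}$, and $\Pi_j$ is the coefficient of $\lambda^j$ in $\exp(p\sum_{1\le i<j}\lambda^ia_i)$. For $r\ge2$ we have $e^{pa_0}\approx r^2\vartheta_0^2$ and $r^{-\mu/b-2}=r^{2-2/b}\le r^2\vartheta_0^2$. So Lemma \ref{Lcorr} applies inductively. As long as $k-3j\ge2$, it gives
\begin{equation}\label{correctors}
(a_j,\phi_j)\in\mathcal P^{k-3j}(r^{j\mu/b}).
\end{equation}

\subsection{$\sum\Psi_j\mapsto\tv$: the approximate solution}\label{ss3}

The sum $\sum\Psi_j$ is accurate only for small $|y|$, and it must be cut off at infinity. Both defects are repaired by integrating the error in time at fixed $y$.

Fix $n\ge2/p$. For $0<\tau\le1$, let $\varrho=(\tau^{2b}+|y|^2)^{1/2}$ and define the weights
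\[
(\vartheta,\ \eta,\ \mathsf A)=
\begin{cases}
(\tau^\sigma\varrho^{-\sigma/b},\ \varrho^{\mu/b},\ \varrho^{-\gamma/b}),&\varrho\le1,\\
(\tau^\sigma\varrho^{-2},\ 1,\ \varrho^{-n}),&\varrho\ge1,
\end{cases}
\qquad P=\frac{\vartheta\varrho^2}\tau .
\]
Then $\vartheta,\eta\le1$. For $|y|\le2$ we have
\[
\vartheta\approx\langle r\rangle^{-\sigma/b},\qquad \eta\approx\tau^\mu\langle r\rangle^{\mu/b},\qquad P\approx\tau^{2b-1}\langle r\rangle^2\vartheta .
\]
Write $f\in S(g)$ if $|\partial_y^\alpha f|\lesssim g\varrho^{-|\alpha|}$, and put $\cS(g)=S(g)\times S(gP)$. These bounds are required only up to a finite order, which is counted below. Call $\Psi=(a,\phi)$ \emph{admissible} if
\[
e^a\approx\mathsf A,\qquad\nabla a\in S(\varrho^{-1}),\qquad\phi\in S(P).
\]
The definitions give
\[
\tau P\varrho^{-2}=\vartheta,\qquad \tau^{2\sigma-1}\mathsf A^p\le\vartheta P,\qquad \tau\varrho^{-2}\le\eta\vartheta P .
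\]
Suppose that $\Psi$ is admissible and that $\Phi\in\cS(g)$ with $g\lesssim1$. Then $\Psi+\Phi$ is admissible, and inserting these three relations in \eqref{N} gives
\begin{equation}\label{calc}
\cN(\Psi)\in\cS(\vartheta),\qquad \cN(\Psi+\Phi)-\cN(\Psi)\in\cS(g\vartheta),
\end{equation}
with a loss of two derivatives.

\begin{lemma}\label{Lapprox}
There is $C_1$ with the following property. Given $n\ge2/p$ and integers $m,N\ge1$, there are $b$ as in Lemma \ref{Lprofile}, a time $\tau_0>0$, and a function $\tv=e^{a+i\phi}$ such that the following hold for $0<\tau\le\tau_0$ and $|\alpha|\le m+3$, with $V$ and $R$ as in \eqref{approxeq}:
\begin{enumerate}
\item $|\tv|\approx\mathsf A$ and $V\lesssim\tau^{2b-2}$;
\item $|\partial^\alpha a|+|\partial^\alpha\phi|\lesssim\tau^{-|\alpha|}$ if $\alpha\ne0$;
\item $\tau|\nabla^2\phi|\le C_1$;
\item $|\partial^\alpha R|\lesssim\tau^N\jy^{-N}$.
\end{enumerate}
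\end{lemma}

\begin{proof}
Choose integers $J$, $L$ and $k$ by
\[
J\sigma\ge N+m+5,\qquad L(1-2b_*)\ge J\sigma,\qquad k=m+5+4J+3L .
\]
They do not depend on $b$. Apply Lemma \ref{Lprofile} with this $k$, taking $b$ so close to $b_*$ that $\mu\ge1-2b_*$.

\emph{The first approximation.} Let $\Psi^{\rm in}=\sum_{j=0}^L\Psi_j$. On $|y|\le2$, the pair $\Psi_0$ is admissible by Lemma \ref{Lprofile}, and $\Psi_j\in\cS(\eta^j)$ for $j\ge1$ by \eqref{correctors}. All terms of $\cE(\Psi^{\rm in})$ of order at most $L$ cancel. What remains consists of terms of higher order and the Taylor remainder of the exponential. Estimating them as in \eqref{calc} gives $\cE(\Psi^{\rm in})\in\cS(\eta^L\vartheta)$ on $|y|\le2$.

Let $\chi$ be a smooth cutoff equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. Put
\[
\Psi=\chi\Psi^{\rm in}+(1-\chi)(-n\log|y|,\,0).
\]
This pair is admissible. For $|y|\ge1$ we have $\eta=1$ and
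\[
\cE(\Psi)=\chi\,(\cE-\cN)(\Psi^{\rm in})+\cN(\Psi)\in\cS(\vartheta).
\]
So $\cE(\Psi)\in\cS(\eta^L\vartheta)$ everywhere, with $m+3+4J$ derivatives.

\emph{Improving the error.} Suppose that $\Psi$ is admissible and that $\cE(\Psi)\in\cS(\eta^L\vartheta^\lambda)$ for some $\lambda\ge1$. Let $\zeta=\zeta(r)$ be smooth, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. In the region $r\ge1$ we have $\varrho\approx|y|$. There the weight of each component $\cE_i$ is comparable to $\tau^{e_i}$ times a function of $y$ alone, where $e_1=\lambda\sigma$ and $e_2=(\lambda+1)\sigma-1$. Define
\[
\Phi_i=-\zeta\int_0^\tau\cE_i\,\frac{d\tau'}{\tau'}\quad\text{if }e_i>0,\qquad
\Phi_i=\int_\tau^1\zeta\,\cE_i\,\frac{d\tau'}{\tau'}\quad\text{if }e_i\le0 .
\]
In both cases only points with $r\ge1$ enter the integral, and $\Phi_i$ vanishes for $r\le1$. The first integral loses nothing. The second loses at most a factor $\log\big(\min(1,|y|^{1/b})/\tau\big)\lesssim\vartheta^{-1/2}$. Thus $\Phi\in\cS(\eta^L\vartheta^{\lambda-1/2})$.

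The pair $\cE(\Psi)+\tau\partial_\tau\Phi$ belongs to $\cS(\eta^L)$ and is supported in $r\le2$, where $\vartheta\approx1$. By \eqref{calc},
\[
\cE(\Psi+\Phi)=\big(\cE(\Psi)+\tau\partial_\tau\Phi\big)+\big(\cN(\Psi+\Phi)-\cN(\Psi)\big)\in\cS(\eta^L\vartheta^{\lambda+1/2}).
\]
Each such step costs two derivatives. After $2J$ steps we have an admissible pair $(a,\phi)$ with $\cE\in\cS(\eta^L\vartheta^J)$, and $m+3$ derivatives remain.

\emph{The four bounds.} Since $\sigma>b$ and $\varrho\ge\tau^b$, we have $\vartheta\varrho\le\tau^b$. Hence $V\lesssim\vartheta^2\varrho^2\tau^{-2}\le\tau^{2b-2}$, which gives (1). Admissibility and $P\le\tau^{-1}\min(1,\varrho^2)$ give (2). Since $L\mu\ge J\sigma$, we have $\eta^L\vartheta^J\lesssim\tau^{J\sigma}\jy^{-2J}$, which gives (4).

For $|y|\ge1$ we have $\tau|\nabla^2\phi|\lesssim\vartheta\le\tau^\sigma$. For $|y|\le1$, the function $\phi$ differs from $\tau^{2b-1}\phi_0$ by an element of $S(\eta P)$. That element contributes $O(\eta\vartheta)=O(\tau^{\min(\sigma,\mu)})$ to $\tau\nabla^2\phi$. The eigenvalues of $\tau\nabla_y^2(\tau^{2b-1}\phi_0)$ are $W$ and $W+\dot W$. So (3) follows from Lemma \ref{Lprofile}(1) when $\tau_0$ is small.
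\end{proof}

\subsection{$\cL^{-1}:\tau^{M+A}X\to\tau^MX$}\label{ss4}

Let $m\ge2$, let $\tv$ be given by Lemma \ref{Lapprox}, and define
\[
\cL w=i\partial_\tau w+\tfrac12\Delta w-(V+R)w-pV\tv\,\Re(w/\tv),\qquad
\|w\|_X=\sum_{|\alpha|+|\delta|\le m}\|y^\delta\partial^\alpha w\|_{H^1}.
\]
The potential $V$ is much larger than $1/\tau$, so a direct $L^2$ estimate would grow faster than any power of $\tau$. The energy below involves only $\nabla^2\phi$ at leading order, and it grows polynomially.

\begin{lemma}\label{Llinear}
There is $C_2$ such that the following holds when $\tau_0$ is small. Let $A=(2m+1)(m+4)$ and $M\ge C_2$. There is a real-linear map $f\mapsto w=\cL^{-1}f\in C((0,\tau_0];X)$ with $\cL w=f$ and
\[
\sup_{\tau\le\tau_0}\tau^{-M}\|w(\tau)\|_X\lesssim\sup_{\tau\le\tau_0}\tau^{-M-A}\|f(\tau)\|_X .
\]
The implicit constant does not increase when $\tau_0$ is decreased.
\end{lemma}

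\begin{proof}
We can write $\cL w=i\partial_\tau w+\frac12\Delta w-V_1w-V_2\bar w$, where $V_1=(1+\frac p2)V+R$ and $V_2=\frac p2Ve^{2i\phi}$. By Lemma \ref{Lapprox},
\begin{equation}\label{Vi}
|\partial^\alpha V_i|\lesssim\tau^{-2-|\alpha|}\qquad(|\alpha|\le m+3).
\end{equation}
So the flow of $\cL$ preserves $H^1$, $H^3$ and $X$ on compact subintervals of $(0,\tau_0]$.

\emph{The $H^1$ bound.} Let $\cL w=0$ with $w\in H^3$. Put $z=w/\tv$, $\rho=|\tv|^2$ and $\mathcal D=\partial_\tau+\nabla\phi\cdot\nabla$. By \eqref{approxeq},
\[
i\mathcal Dz=\Theta:=-\frac1{2\rho}\nabla\cdot(\rho\nabla z)+pV\Re z,
\]
and
\[
\partial_\tau\rho+\nabla\cdot(\rho\nabla\phi)=2\rho\Im R,\qquad
\frac{\mathcal DV}V=\frac{2\sigma-2}\tau-\frac p2\Delta\phi+p\Im R .
\]
Define
\[
\cH=\int\rho\,\mathfrak h\,dy,\qquad \mathfrak h=\tfrac12|\nabla z|^2+pV(\Re z)^2+|z|^2 .
\]
Differentiate in $\tau$, using $\mathcal D\nabla z=\nabla\mathcal Dz-\nabla^2\phi\,\nabla z$. The first two terms of $\mathfrak h$ produce $2\Re\int\rho\,\bar\Theta\,\mathcal Dz$, which is zero. What remains is
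\[
\cH'=\int\rho\Big(-\nabla^2\phi(\nabla z,\nabla\bar z)+p(\mathcal DV)(\Re z)^2-2pV\Re z\,\Im z+2\mathfrak h\Im R\Big)dy .
\]
By Lemma \ref{Lapprox}, $\|V\|_{L^\infty}^{1/2}+\|R\|_{L^\infty}=o(1/\tau)$ and $|\nabla^2\phi|\le C_1/\tau$. So for small $\tau_0$ we have $\cH'\le2C_2\cH/\tau$, where $C_2$ depends only on $C_1$, $d$ and $p$.

Since $\tv\nabla z=\nabla w-w\nabla(a+i\phi)$, we have $\tau\|w\|_{H^1}\lesssim\cH^{1/2}\lesssim\tau^{-1}\|w\|_{H^1}$. By density, every $H^1$ solution satisfies
\[
\|w(\tau)\|_{H^1}\lesssim\frac1{\tau\tau'}\Big(\frac\tau{\tau'}\Big)^{C_2}\|w(\tau')\|_{H^1}\qquad(0<\tau'\le\tau\le\tau_0).
\]
Now let $\cL w=f$ on $[\tau_1,\tau_0]$ with $w(\tau_1)=0$. Duhamel's formula gives, uniformly in $\tau_1$,
\begin{equation}\label{duhamel}
\|f\|_{H^1}\lesssim\tau^e\ \text{ with }e>C_2\quad\Longrightarrow\quad\|w\|_{H^1}\lesssim\tau^{e-1}.
\end{equation}

\emph{Higher norms.} Suppose that $\|f\|_X\le\tau^{M+A}$. For $|\alpha|+|\delta|\le m$, give $y^\delta\partial^\alpha w$ the level $j=|\alpha|+2|\delta|\le2m$. The commutator $[\cL,y^\delta\partial^\alpha]w$ is a sum of terms of lower level, which again have at most $m$ derivatives and weights in total. By \eqref{Vi}, their coefficients have norm $O(\tau^{-m-3})$ as multipliers on $H^1$. Induction on $j$ with \eqref{duhamel} gives
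\[
\|y^\delta\partial^\alpha w\|_{H^1}\lesssim\tau^{M+A-1-j(m+4)},
\]
and so $\|w\|_X\lesssim\tau^{M+1}$. The same estimate, applied to the forcing $f\mathbf 1_{[\tau_1',\tau_1]}$, shows that these solutions form a Cauchy family as $\tau_1\to0$. Their limit is $\cL^{-1}f$.
\end{proof}

\subsection{$\tv\mapsto v\mapsto u$}\label{ss5}

\begin{proof}[Proof of Proposition \ref{main}]
Choose an integer $n\ge\max(K+d,2/p)$, and then
\[
m=2n+2d+1,\qquad M\ge\max(C_2,A+m+4),\qquad N\ge M+A+m+2d+2 .
\]
This choice is not circular, because $C_2$ depends only on $d$ and $p$. Let $b$ and $\tv$ be given by Lemma \ref{Lapprox}. Then
\begin{equation}\label{tvb}
\jy^{-n}\lesssim|\tv|\lesssim\tau^{-d/2}\jy^{-n},\qquad|\partial^\alpha\tv^{\pm1}|\lesssim\tau^{-|\alpha|}|\tv|^{\pm1}.
\end{equation}
The function $v=\tv+w$ solves \eqref{veq} if and only if
\begin{equation}\label{weq}
\cL w=\mathcal G(w)-R\tv-Rw,
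\end{equation}
where
\[
\mathcal G(w)=V\tv\,G(w/\tv),\qquad G(z)=|1+z|^p(1+z)-1-z-p\Re z .
\]
The function $G$ is smooth for $|z|\le\frac12$ and vanishes to second order at $0$. Lemma \ref{Lapprox}(4) and \eqref{tvb} give
\[
\|R\tv\|_X\lesssim\tau^{M+A+1},\qquad\|Rw\|_X\lesssim\tau^{A+1}\|w\|_X .
\]

By the Sobolev embedding and the choice of $m$,
\begin{equation}\label{sob}
\|\jy^n\partial^\alpha w\|_{L^\infty}\lesssim\|w\|_X\qquad\text{for }|\alpha|\le\tfrac{m+1}2 .
\end{equation}
In particular $|w/\tv|\le\frac12$ when $\|w\|_X$ is small. By the chain rule and \eqref{tvb}, a derivative of $\mathcal G(w)$ of order $j\le m+1$ is bounded by a finite sum of terms
\[
\tau^{-m-3}\jy^{n(l-1)}\prod_{i=1}^l|\partial^{\alpha_i}w|,\qquad l\ge2,\quad\sum|\alpha_i|\le j .
\]
Estimate the factor with the most derivatives in $L^2$, together with the weight $y^\delta$. Each other factor has at most $\frac{m+1}2$ derivatives, and \eqref{sob} applies to it. The same argument applies to the differential of $\mathcal G$. Thus, for $w$ and $w'$ small in $X$,
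\[
\|\mathcal G(w)-\mathcal G(w')\|_X\lesssim\tau^{-m-3}\big(\|w\|_X+\|w'\|_X\big)\|w-w'\|_X .
\]

Consider the ball $\sup_{\tau\le\tau_0}\tau^{-M}\|w(\tau)\|_X\le1$. On it, the right side of \eqref{weq} is $O(\tau^{M+A+1})$ in $X$, and it obeys the corresponding Lipschitz bound. By Lemma \ref{Llinear}, the map $w\mapsto\cL^{-1}(\mathcal G(w)-R\tv-Rw)$ has size and Lipschitz constant $O(\tau_0)$ on this ball. For small $\tau_0$ it has a fixed point.

We obtain a solution $v\in C((0,\tau_0];\Sigma^K)$ of \eqref{veq}. By \eqref{sob} and \eqref{tvb}, it satisfies $|v|\approx|\tv|\approx\mathsf A$. Define $u$ on $[1/\tau_0,\infty)$ by \eqref{PC}, and translate time so that $1/\tau_0$ becomes $0$. Then $u_0\in\Sigma^K$, and $u$ is the solution given by Theorem \ref{wp}. For $t\ge1$ we have $t+1/\tau_0\approx t$, so $|v|\approx\mathsf A$ gives \eqref{pointwise}. Finally, $\gamma>0$ because $b<\sigma$.
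\end{proof}

\section{The scattering state}\label{s3}

In the short range case, the solutions just constructed scatter in $L^2$ by Theorem \ref{wp}. The singularity of $v$ at $\tau=0$ appears in the Fourier transform of the scattering state. Recall that the weight of order $\frac2p-\frac d2$ is the one preserved by the scaling of \eqref{NLS}.

\begin{corollary}\label{scat}
Let $d\ge3$ and $\frac2d<p<\frac4{d+2\sqrt{d-1}}$. For every $K\ge1$, the solution of Proposition \ref{main} has a scattering state $u_+$ with
\[
|\widehat{u_+}(y)|\approx|y|^{-\gamma/b}\qquad\text{for almost every }|y|\le1 .
\]
Hence $u_+\notin L^1$, and $u_+\notin H^{0,s}$ for any $s\ge s_0=\frac d2-\frac\gamma b$. Moreover $0<s_0<\frac2p-\frac d2$.
\end{corollary}

\begin{proof}
Theorem \ref{wp} and the asymptotics of free waves show that $t^{d/2}|u(t,ty)|$ converges to $|\widehat{u_+}(y)|$ in $L^2$. Pass to a sequence of times along which the convergence holds almost everywhere. Then \eqref{pointwise} gives the stated bounds.

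Since $\widehat{u_+}$ is unbounded, $u_+\notin L^1$. Since $\widehat{u_+}\in L^2$, we have $s_0>0$. The space $H^{s_0}$ embeds in $L^{db/\gamma}$, and $\widehat{u_+}$ does not belong to $L^{db/\gamma}$. So $u_+\notin H^{0,s_0}$. Finally,
\[
s_0=\frac2p+\frac d2-\frac d{2b}<\frac2p-\frac d2,
\]
because $b<\frac12$.
\end{proof}

For these powers, therefore, large data scattering in the scale invariant weighted space is false, even if the data have arbitrarily many additional derivatives and weights.

\end{document}
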